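\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\tr}{tr}

\title{Finite generation of generalized Demailly-Semple algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

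Let $J_{k,p}\to X$ be the bundle of $k$-jets of holomorphic germs $(\CC^p,0)\to X$, where $X$ is a complex manifold of dimension $n$. Changes of coordinates in the source give a fibrewise action of the non-reductive group $\GG_{k,p}=\UU_{k,p}\rtimes\GL(p)$, with unipotent radical $\UU_{k,p}$. The invariants of the subgroup $\GG'_{k,p}=\UU_{k,p}\rtimes\SL(p)$ form the generalized Demailly-Semple algebra
\[
E^n_{k,p}=\calo((J_{k,p})_x)^{\GG'_{k,p}}.
\]
The fibre $(J_{k,p})_x$ is a sum of $n$ copies of one representation of dimension $N=\binom{k+p}{p}-1$. The algebra $E^n_{k,p}$ is finitely generated for every $n$ exactly when $\GG'_{k,p}$ is a Grosshans subgroup of $\SL(N)$, that is, when $\calo(\SL(N))^{\GG'_{k,p}}$ is finitely generated.

For $p=1$, where $\GG'_{k,1}$ is written $\UU_k$, these algebras were introduced by Demailly \cite{dem} in his refinement of the approach of Green and Griffiths \cite{gg} to hyperbolicity. Pacienza and Rousseau \cite{PR} extended the construction to all $p$. For $p=1$ finite generation was proved by Rousseau \cite{rousseau} when $n=k=3$, and by Merker \cite{merker} when $n=k=4$ and when $n=2$, $k=5$. The main theorem of B\'erczi and Kirwan \cite[Corollary 6.3, Theorems 7.1 and 7.2]{BK1} (see also \cite{BK2}) asserts that $\UU_k$ is a Grosshans subgroup of $\SL(k)$ for all $k\ge2$. They conjecture the same for $\GG'_{k,p}$ once $k$ is large in terms of $p$ \cite[Conjectures 9.1--9.3]{BK1}. Their later paper \cite{BK3} proves a different statement, in which the linearization is twisted by a suitable character.

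We will determine the Grosshans property completely for every $p\ge3$: \emph{it holds if and only if $k\le2$}. In particular finite generation fails already for jets of order three, and $E^n_{3,p}$ is not finitely generated whenever $p\ge3$ and $n\ge p+5$. We also treat all but five of the pairs $(k,p)$ with $p\le2$. The outcome is the following table, in which the positive entries follow from known results.
\[
\begin{array}{c|c|c|c}
 & \text{Grosshans} & \text{not Grosshans} & \text{undecided}\\ \hline
p\ge3 & k\le2 & k\ge3 & \text{none}\\
p=2 & k\le2 & k\ge6 & k=3,4,5\\
p=1 & k\le4 & k\ge7 & k=5,6
\end{array}
\]
Our main concern is with jets of low order when $p>1$; the last row is a by-product of the argument for $(k,p)=(6,2)$. The table shows that the conjectures of \cite{BK1} fail for every $p$, and that the main theorem of \cite{BK1} cannot hold for $k\ge7$. (The argument given there takes for granted that a certain orbit closure contains only finitely many orbits.) The results of \cite{BK3} are not affected.

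The method is to pass from $E^n_{k,p}$ to smaller algebras by localizations and retractions, until the obstruction can be seen on a single curve. The obstructions themselves are of known kinds. The first is a non-trivial additive torsor over the cone on a plane curve. This is the geometry behind Roberts' counterexample \cite{roberts} to Hilbert's fourteenth problem, and such torsors are studied by Brenner \cite{brenner}. The second is a nef line bundle which is not semiample, as in Zariski's work \cite{zariski}. The use of Cox rings to detect non-finitely generated rings of invariants follows Mukai \cite{mukai}. Closest to \S6 and \S7 is Tevelev's recent counterexample \cite{tevelev} for $\GG_a^2$, which uses weighted blow-ups and an adaptation of Mumford's example of a ruled surface.

We fix notation for jets in \S2. In \S3 we collect the invariant theory which we need and state the main theorems, and in \S4 we relate the problems for $p$ and $p+1$. The case $p=3$ is treated in \S5 when $k=3$, using plane quartics, and in \S6 when $k\ge4$, using pencils of binary forms. Then \S7 deals with $p\le2$. In \S8 we assemble the proofs and record what is left open.

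\section{Jets and jet differentials}

Let $S^i$ be the space of forms of degree $i$ in $z_1,\dots,z_p$, and let $\mathfrak m=(z_1,\dots,z_p)$. The $k$-jets of functions vanishing at $0\in\CC^p$ form the algebra
\[
W_{k,p}=\mathfrak m/\mathfrak m^{k+1}=S^1\oplus\dots\oplus S^k
\]
of dimension $N$. We identify $\GG_{k,p}$ with its automorphism group. An automorphism is a substitution $z_i\mapsto\varphi_i$, where the $\varphi_i\in W_{k,p}$ have independent linear parts, and it lies in $\GG'_{k,p}$ when these linear parts have determinant $1$. The group $\GG'_{k,p}$ has no non-trivial characters, so it is contained in $\SL(W_{k,p})=\SL(N)$.

Coordinates on $X$ centred at $x$ identify $(J_{k,p})_x$ with $W_{k,p}^n$, and thus
\[
E^n_{k,p}=\calo(W_{k,p}^n)^{\GG'_{k,p}}.
\]
Setting the last component equal to zero makes $E^n_{k,p}$ a quotient of $E^{n+1}_{k,p}$.

\section{Grosshans pairs}

Finite generation passes to quotients, to localizations at one element, and to invariants under a reductive group. We will use two further principles.

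The first is the \emph{transfer principle} \cite[\S9]{grosshans}. If $H$ is a closed subgroup of $G$ and $Y$ is a $G$-variety, then
\[
\calo(Y)^H\cong(\calo(Y)\otimes\calo(G)^H)^G.
\]
So $\calo(Y)^H$ is finitely generated if $G$ is reductive and both $\calo(Y)$ and $\calo(G)^H$ are finitely generated.

For the second, let $H$ act on $Y$, and let $Y_0\subset Y$ be stable under a subgroup $H_0$. By a \emph{retraction} we mean a morphism $Y\to Y_0$ which is the identity on $Y_0$ and maps $H$-orbits into $H_0$-orbits. If a retraction exists, then restriction $\calo(Y)^H\to\calo(Y_0)^{H_0}$ is surjective.

In the next three statements $H$ and $H_0$ are linear algebraic groups with no non-trivial characters.

\begin{definition}
If $V$ is a finite-dimensional representation of $H$, we call $(H,V)$ a \emph{Grosshans pair} when $\calo(\SL(V))^H$ is finitely generated.
\end{definition}

\begin{lemma}\label{pairs}
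Let $V=V_0\oplus\dots\oplus V_r$ be a direct sum of representations of $H$, where $r\ge0$, and put $L=\prod\GL(V_i)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $(H,V)$ is a Grosshans pair;
\item[(ii)] $\calo(V^n)^H$ is finitely generated for all $n$;
\item[(iii)] $\calo(V^n)^H$ is finitely generated for some $n\ge\dim V$;
\item[(iv)] $\calo(L)^H$ is finitely generated.
\end{enumerate}
When they hold, $\calo(Y)^H$ is finitely generated for every $L$-variety $Y$ with $\calo(Y)$ finitely generated. In particular each $(H,V_i)$ is a Grosshans pair.
\end{lemma}

\begin{proof}
By transfer, each of (i) and (iv) implies (ii), and (iv) implies the final assertions. Clearly (ii) implies (iii). Assume (iii). The module $\bigoplus V_i^{\dim V_i}$ is a direct summand of $V^n$, and $L$ is the open subset of it on which the product of the determinants, an $H$-invariant, is nonzero. This gives (iv). The case $r=0$ then gives (i), because $\GL(V)\cong\SL(V)\times\CC^*$ as $H$-varieties.
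\end{proof}

\begin{lemma}\label{graded}
Let $V=V_0\oplus\dots\oplus V_r$ as a vector space, and suppose that $H$ preserves the subspaces $V_{\ge i}=V_i\oplus\dots\oplus V_r$. Let $H_0\subset H$ preserve every $V_i$ and have the same image as $H$ in $L=\prod\GL(V_{\ge i}/V_{\ge i+1})$. If $(H,V)$ is a Grosshans pair, then so is $(H_0,V)$.
\end{lemma}

\begin{proof}
Let $P\subset\GL(V)$ be the stabilizer of the filtration. Regard $L$ as its block diagonal subgroup, and let $P_u^-$ be the unipotent radical of the opposite parabolic. The open cell $PP_u^-\cong P\times P_u^-$ is defined by the non-vanishing of the determinants of the induced maps $V_0\oplus\dots\oplus V_i\to V/V_{\ge i+1}$. These are invariant under left multiplication by $H$, so $\calo(PP_u^-)^H$ is finitely generated. The composition $PP_u^-\to P\to L$ is a retraction. Hence $\calo(L)^{H_0}$ is finitely generated, and Lemma \ref{pairs} applies.
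\end{proof}

The following familiar observation will be used in \S6 and \S7.

\begin{lemma}\label{monoid}
Let $R$ be a $\ZZ^r$-graded algebra of functions on a variety $Y$, and let $y\in Y$. Let $\Sigma\subset\ZZ^r$ be the set of degrees of the homogeneous elements of $R$ which do not vanish at $y$. Suppose that there are linear forms $\delta,w$ on $\ZZ^r$ such that
\begin{enumerate}
\item[(a)] every element of $\Sigma$ satisfies either $\delta>0$ or $\delta=w=0$;
\item[(b)] $|w|/\delta$ is unbounded on $\Sigma\cap\{\delta>0\}$.
\end{enumerate}
Then $R$ is not finitely generated.
\end{lemma}

\begin{proof}
If $R$ had finitely many homogeneous generators, the degrees of those which do not vanish at $y$ would generate the monoid $\Sigma$. By (a) an inequality $|w|\le C\delta$ would hold for these degrees, and hence on all of $\Sigma$.
\end{proof}

We can now state our results.

\begin{theorem}\label{main}
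Let $p\ge3$. Then $\GG'_{k,p}$ is a Grosshans subgroup of $\SL(N)$ if and only if $k\le2$. The algebra $E^n_{k,p}$ is finitely generated for all $n$ if $k\le2$. It is not finitely generated if $k\ge3$ and $n\ge N$, or if $k=3$ and $n\ge p+5$.
\end{theorem}

\begin{theorem}\label{small}
Suppose that $p=2$ and $k\ge6$, or that $p=1$ and $k\ge7$. Then $\GG'_{k,p}$ is not a Grosshans subgroup of $\SL(N)$, and $E^n_{k,p}$ is not finitely generated for any $n\ge N$.
\end{theorem}

\section{Restriction to a hypersurface}

For $1\le m<p$ let $H_m\subset\GG'_{k,p}$ be the subgroup fixing $z_1,\dots,z_m$. It is the semi-direct product of a unipotent group and $\SL(p-m)$.

\begin{lemma}\label{fix}
For $1\le m<p$ we have $E^{n+m}_{k,p}\cong\calo(W^n_{k,p})^{H_m}$.
\end{lemma}

\begin{proof}
An $m$-tuple in $W_{k,p}$ with independent linear parts can be completed to a coordinate system of Jacobian $1$. So such tuples form the single orbit $\GG'_{k,p}/H_m$. Its complement in $W_{k,p}^m$ has codimension $p-m+1\ge2$, and may be removed without changing the ring of functions.
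\end{proof}

Part (ii) of the next proposition is the essential point: one extra variable gives access to jets of several different orders at once.

\begin{prop}\label{restrict}
Let $p\ge1$.
\begin{enumerate}
\item[(i)] $E^n_{k,p}$ is a quotient of $E^{n+1}_{k,p+1}$.
\item[(ii)] If $(\GG'_{k,p+1},W_{k,p+1})$ is a Grosshans pair, then so is
\[
(\GG'_{k,p},\ W_{1,p}\oplus W_{2,p}\oplus\dots\oplus W_{k,p}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Regard $\GG'_{k,p}$ as the subgroup of $H_1\subset\GG'_{k,p+1}$ consisting of the substitutions which involve only $z_2,\dots,z_{p+1}$. Setting $z_1=0$ gives a homomorphism $H_1\to\GG'_{k,p}$ and a retraction $W^n_{k,p+1}\to W^n_{k,p}$. With Lemma \ref{fix} this proves (i).

Under the hypothesis of (ii), Lemmas \ref{pairs} and \ref{fix} show that $(H_1,W_{k,p+1})$ is a Grosshans pair. Let $V_j\subset W_{k,p+1}$ be spanned by the monomials of degree $j$ in $z_1$. The group $H_1$ preserves each $V_{\ge j}$, and it acts on the successive quotients through $\GG'_{k,p}$. By Lemma \ref{graded}, $(\GG'_{k,p},W_{k,p+1})$ is a Grosshans pair. As $\GG'_{k,p}$-modules, $V_0=W_{k,p}$ and $V_j\cong\CC\oplus W_{k-j,p}$ for $1\le j<k$. Lemma \ref{pairs} now gives (ii).
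\end{proof}

\section{Jets of order three and plane quartics}

In this section $k=p=3$. We write $W=W_{3,3}$ and $\partial_i=\partial/\partial z_i$, and $e_3=(0,0,1)$.

\begin{theorem}\label{three}
The algebra $E^8_{3,3}$ is not finitely generated.
\end{theorem}

We will reduce the theorem to a statement about an auxiliary algebra. Let $t\in\CC$, $a\in\CC^3$ and $m=(m_1,m_2,m_3)\in(S^3)^3$. Let $(b,c)\in S^2\times S^3$ act by
\begin{equation}\label{act0}
(t,a,m)\longmapsto\bigl(t-(\partial_3b)(a),\ a,\ m+bz+ca\bigr),
\end{equation}
where $z=(z_1,z_2,z_3)$, and let $R_0$ be the algebra of invariant polynomials. It contains the coefficients of the quartic form
\[
\Gamma(z)=\det(a,z,m(z)).
\]
Theorem \ref{three} follows from Lemmas \ref{reduce3} and \ref{quartic} below.

\begin{lemma}\label{reduce3}
If $E^8_{3,3}$ is finitely generated, then so is $R_0[\Gamma(e_3)^{-1}]$.
\end{lemma}

\begin{proof}
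By Lemma \ref{fix} we have $E^8_{3,3}=\calo(W^6)^{H_2}$. Here $H_2=K\rtimes T$, where
\[
K=\{z_3\mapsto z_3+b+b' : b\in S^2,\ b'\in S^3\},\qquad
T=\{z_3\mapsto z_3+l_1z_1+l_2z_2\}.
\]
Put $\overline W=W/\langle z_1,z_2\rangle=V\oplus S^3$, where $V=\CC z_3\oplus S^2$. As a $K$-module $\overline W$ is a direct summand of $W$. The action of $K$ on it is
\begin{equation}\label{Kact}
\lambda z_3+Q+C\longmapsto\lambda z_3+(Q+\lambda b)+(C+b\,\partial_3Q+\lambda b')
\end{equation}
for $Q\in S^2$ and $C\in S^3$. Let $R=\calo(\overline W^6)^{K\times\SL(6)}$.

\smallskip
\noindent\emph{Step 1: a description of $R$.}
Given six vectors $(h_i,C_i)\in V\oplus S^3$, put
\[
\psi=\det(\,\cdot\,,h_1,\dots,h_6)\in V^*,\qquad t=\psi(z_3),\qquad \phi=\psi|_{S^2}.
\]
The locus $\phi=0$ has codimension two, since there the $h_i$ are either dependent or all in $S^2$. Off this locus $\psi$ determines $(h_i)$ up to $\SL(6)$. Moreover there is a linear map $\tilde M:V\to S^3$ with $\tilde Mh_i=C_i$, which is unique up to adding $c\psi$ with $c\in S^3$. So $\calo(\overline W^6)^{\SL(6)}$ consists of the polynomials in $(\psi,\tilde M)$ which are unchanged by these additions.

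By \eqref{Kact}, the element $b'$ only adds $b'$ to $\tilde M(z_3)$. An element of $R$ therefore depends on $\tilde M$ only through $M=\tilde M|_{S^2}$. Reading off the action of $b$ from \eqref{Kact} as well, we find that $R$ is the algebra of polynomials in $(t,\phi,M)$ invariant under
\begin{equation}\label{act1}
(t,\phi,M)\longmapsto(t-\phi(b),\ \phi,\ M+b\,\partial_3+c\,\phi),\qquad (b,c)\in S^2\times S^3.
\end{equation}

\smallskip
\noindent\emph{Step 2: $R_0$ is a quotient of $R$.}
For $Q\in S^2$ the derivative $\partial_3Q$ is a linear form, so we can define
\[
\phi_a(Q)=(\partial_3Q)(a)\in\CC,\qquad M_m(Q)=(\partial_3Q)(m)\in S^3.
\]
On the subspace of triples $(t,\phi_a,M_m)$ the action \eqref{act1} becomes \eqref{act0}. In general we can write uniquely $\phi=\phi_a+\epsilon$ and $M=M_m+M'$, with $\epsilon$ and $M'$ vanishing on $z_3S^1$. Under \eqref{act1},
\[
m\mapsto m+bz+ca,\qquad M'\mapsto M'+c\,\epsilon,\qquad \divg m\mapsto\divg m+5b+\partial_ac,
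\]
where $\partial_a=\sum a_i\partial_i$. The trace of $\partial_a\circ M'\in\mathrm{End}(S^2)$ increases by $\epsilon(\partial_ac)$. Consequently
\[
t'=t+\tfrac15\bigl(\epsilon(\divg m)-\tr(\partial_a\circ M')\bigr)
\]
changes by $-\phi(b)+\epsilon(b)=-(\partial_3b)(a)$. Thus $(t,\phi,M)\mapsto(t',\phi_a,M_m)$ is a retraction, and restriction maps $R$ onto $R_0$.

\smallskip
\noindent\emph{Step 3: removing $T$.}
Identify $(S^2)^*$ with $\wedge^5S^2$. For $\phi=Q_1\wedge\dots\wedge Q_5$ put
\[
\Theta=\sum_{i<j}(-1)^{i+j}\Bigl(\bigwedge_{l\ne i,j}Q_l\Bigr)\otimes
\bigl(\partial_3Q_i\cdot MQ_j-\partial_3Q_j\cdot MQ_i\bigr)\ \in\ \wedge^3S^2\otimes S^4.
\]
This is alternating in the $Q_i$, so it is bilinear in $(\phi,M)$. It is invariant under \eqref{act1}, because the terms in $b$ cancel and $\phi(Q_i)=0$. It is $T$-equivariant, because $T$ commutes with $\partial_3$.

The vectors $z_1^2\wedge z_1z_2\wedge z_2^2$ and $\partial_3^3$ are highest weight vectors for $\SL(3)$ with the same weight. So there is an $\SL(3)$-map $\wedge^3S^2\to\mathrm{Sym}^3\langle\partial_1,\partial_2,\partial_3\rangle$ taking the first to the second. Apply it to the first factor of $\Theta$, and let the resulting operator act on the second factor. We obtain a $T$-equivariant linear form
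\[
\theta=\theta_1z_1+\theta_2z_2+\theta_3z_3,\qquad\theta_i\in R\subset\calo(W^6)^K.
\]
The function $\theta_3$ is $T$-invariant, and $T$ translates $\theta_1/\theta_3$ and $\theta_2/\theta_3$ by $l_1$ and $l_2$. Hence
\[
\calo(W^6)^K[\theta_3^{-1}]=E^8_{3,3}[\theta_3^{-1}][\theta_1,\theta_2],
\]
which is finitely generated by hypothesis. Restricting to $\overline W^6$ and taking $\SL(6)$-invariants shows that $R[\theta_3^{-1}]$ is finitely generated.

Finally we evaluate $\theta_3$ at $(\phi_a,M_m)$. We may take $Q_1,Q_2,Q_3$ to be $z_1^2,z_1z_2,z_2^2$, which are killed by both $\partial_3$ and $M_m$. Only the term $(i,j)=(4,5)$ survives. The linear forms $\partial_3Q_4$ and $\partial_3Q_5$ have wedge product a fixed nonzero multiple of $a$. So $\theta$ is a nonzero constant times $\partial_3^3\Gamma$, and $\theta_3$ is a nonzero constant times $\Gamma(e_3)$. The lemma now follows from Step 2.
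\end{proof}

\begin{lemma}\label{quartic}
The algebra $R_0[\Gamma(e_3)^{-1}]$ is not finitely generated.
\end{lemma}

\begin{proof}
For $a\ne0$ the sequence
\[
0\to S^2\oplus S^3\xrightarrow{\ bz+ca\ }(S^3)^3\xrightarrow{\ \det(a,z,m)\ }\{\Gamma\in S^4:\Gamma(a)=0\}\to0
\]
is exact. Indeed after a change of coordinates we have $a=e_3$ and $\Gamma=z_1m_2-z_2m_1$, and exactness is then clear. For $i=1,2$ put
\[
u_i=3t+(\partial_3\divg m)(a)-\frac{2(\partial_3m_i)(a)}{a_i}.
\]
Write $\beta=(\partial_3b)(a)$ and $\beta'=(\partial_3c)(a)$. Under \eqref{act0} the three summands of $u_i$ change by $-3\beta$, by $5\beta+2\beta'$ and by $-2\beta-2\beta'$, so $u_i$ is invariant. Together with the exact sequence this gives
\[
R_0[a_i^{-1}]=\calo\bigl(\{(a,\Gamma):a_i\ne0,\ \Gamma(a)=0\}\bigr)[u_i].
\]
Since $(\partial_3^2\Gamma)(a)=2\det(a,e_3,(\partial_3m)(a))$, the two coordinates are related by
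\[
u_2=u_1+\gamma,\qquad\gamma=\frac{(\partial_3^2\Gamma)(a)}{a_1a_2}.
\]

Let $\FF$ be the field of rational functions in the coefficients of $\Gamma$, and let $B=\FF[a_1,a_2,a_3]/(\Gamma(a))$. We have $R_0=R_0[a_1^{-1}]\cap R_0[a_2^{-1}]$, and therefore
\[
R_\FF:=R_0\otimes_{\calo(S^4)}\FF=B[a_1^{-1}][u_1]\cap B[a_2^{-1}][u_2].
\]
It suffices to show that $R_\FF$ is not finitely generated over $\FF$. Grade it by $\deg a_i=1$ and $\deg u_i=0$.

The ring $B$ is free over $\FF[a_1,a_2]$ with basis $1,a_3,a_3^2,a_3^3$. So $B[a_1^{-1}]\cap B[a_2^{-1}]=B$, and
\[
\mathcal H=B[(a_1a_2)^{-1}]\big/\bigl(B[a_1^{-1}]+B[a_2^{-1}]\bigr)
\]
has basis $a_1^{-i}a_2^{-j}a_3^l$, where $i,j\ge1$ and $0\le l\le3$. Thus $\mathcal H$ vanishes in degree $2$. The class of $\gamma$ in $\mathcal H$ is $12\,\Gamma(e_3)\,a_3^2/(a_1a_2)$, which is nonzero.

An element of $R_\FF$ is given by an identity
\[
\sum_{i\le j}f_iu_1^i=\sum_{i\le j}g_i(u_1+\gamma)^i,\qquad f_i\in B[a_1^{-1}],\quad g_i\in B[a_2^{-1}].
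\]
Its leading coefficient $f_j=g_j$ lies in $B$, so $R_\FF$ vanishes in negative degrees. In degree $0$ the leading coefficient is a nonzero constant, and the relation $f_{j-1}-g_{j-1}=jf_j\gamma$ forces $j=0$. So the degree $0$ part of $R_\FF$ is $\FF$.

In degree $2$, choose any $j$ and put $f_j=g_j=a_1^2$. Comparing coefficients of $u_1^{j-1},u_1^{j-2},\dots$ in turn prescribes each $f_i-g_i$ as an element of degree $2$ in $B[(a_1a_2)^{-1}]$. These equations can be solved, because $\mathcal H$ vanishes in degree $2$. So the degree $2$ part of $R_\FF$ is infinite-dimensional. This is impossible in a finitely generated non-negatively graded algebra whose degree $0$ part is $\FF$.
\end{proof}

\section{Jets of higher order and pencils of binary forms}

Our aim in this section is to prove

\begin{theorem}\label{four}
If $k\ge4$ then $(\GG'_{k,3},W_{k,3})$ is not a Grosshans pair.
\end{theorem}

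Proposition \ref{restrict} lets us work in two variables $x,y$, so here $S^i$ denotes the space of binary forms of degree $i$. Write $\phi=\phi_0x^2+\phi_1xy+\phi_2y^2$ and $q=(q_0,q_1,q_2)$. Let $\calx$ be the variety of quadruples
\[
([q],[\phi],[c],\Lambda)\in\PP^2\times\PP(S^2)\times\PP(S^k)\times\mathrm{Grass}(2,S^{k+2})
\]
such that $\sum\phi_iq_i=0$ and $\phi c\in\Lambda$. It is a tower of projective bundles. Let $\hat\calx\to\calx$ be the $(\CC^*)^4$-bundle with points $(q,\phi,c,\omega)$, where $\omega$ is a Pl\"ucker vector of $\Lambda$. Then
\[
\calo(\hat\calx)=\bigoplus_{(j,l,m,e)\in\ZZ^4}H^0(\calx,\calo(j,l,m,e)).
\]
Again the proof has two parts.

\begin{lemma}\label{reduce4}
If $k\ge4$ and $(\GG'_{k,3},W_{k,3})$ is a Grosshans pair, then $\calo(\hat\calx)$ is finitely generated.
\end{lemma}

\begin{proof}
By Proposition \ref{restrict}(ii) and Lemma \ref{pairs}, the group $\GG'_{k,2}$ has finitely generated invariants on $W^2_{k-2,2}\times W^n_{k,2}$ for all $n$. The open subset of $W^2_{k-2,2}$ on which the Jacobian at $0$ is nonzero is $\CC^*\times\GG'_{k,2}/K$, where $K$ is the kernel of $\GG'_{k,2}\to\GG'_{k-2,2}$. Inverting the Jacobian, we see that $(K,W_{k,2})$ is a Grosshans pair.

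Since $k\ge4$, the group $K$ is the vector group of the maps $h\mapsto h+\xi h$, where $\xi$ is a vector field with coefficients in $S^{k-1}\oplus S^k$. Let $\mathfrak a\subset K$ consist of the vector fields with coefficients in $S^{k-1}$. Put $V_1=S^2\oplus S^k$, and let $V_0$ be the sum of the other graded pieces of $W_{k,2}$. Elements of $\mathfrak a$ map $S^1$ to $S^{k-1}$ and $S^2$ to $S^k$, and they kill the other pieces. So they preserve $V_0$ and $V_1$. Vector fields with coefficients in $S^k$ map $S^1$ to $S^k$ and kill the other pieces. Lemmas \ref{graded} and \ref{pairs} show that $(\mathfrak a,V_1)$ is a Grosshans pair.

Let $Z$ be the variety of flags $F_1\subset F_2\subset F_4$ in $V_1$, with $\dim F_i=i$, together with a Pl\"ucker vector for each $F_i$. Then $\calo(Z)$ is the Cox ring of a partial flag variety and is finitely generated. Hence so is $\calo(Z)^{\mathfrak a}$.

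Outside a subset of $Z$ of codimension two, the projection to $S^2$ is injective on $F_2$ and surjective on $F_4$. Such a flag is the image of a flag
\[
\CC q\subset\ker\phi\subset S^2\oplus\CC c\qquad(q\in S^2,\ \phi\in(S^2)^*,\ c\in S^k)
\]
under $1+M$, for some $M\in\Hom(S^2,S^k)$ which is unique modulo $\CC\,c\phi$. The Pl\"ucker vectors fix the scaling of $q$, $\phi$ and $c$, and $\mathfrak a$ acts by translating $M$.

The surjection
\[
\Hom(S^2,S^k)\to S^{k+2},\qquad M\mapsto h=x^2M(y^2)-2xy\,M(xy)+y^2M(x^2),
\]
kills $\mathfrak a$. Its kernel has dimension $2k$ and so equals $\mathfrak a$. Identify $\phi$ with the binary form $\phi(y^2)x^2-2\phi(xy)xy+\phi(x^2)y^2$, and write $q$ in the coordinates dual to $\phi_0,\phi_1,\phi_2$. Then the map $c\phi$ is sent to the product $\phi c$.

Thus $\calo(Z)^{\mathfrak a}$ consists of the functions of $(q,\phi,c,h)$, with $q,\phi,c\ne0$ and $\sum\phi_iq_i=0$, which depend on $h$ only through $\omega=h\wedge\phi c$. The locus $\omega=0$ has codimension $k+2$, so $\calo(Z)^{\mathfrak a}=\calo(\hat\calx)$.
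\end{proof}

\begin{lemma}\label{conics}
The algebra $\calo(\hat\calx)$ is not finitely generated.
\end{lemma}

\begin{proof}
Let $\calx_0\subset\calx$ be the fibre over the pencil $\Lambda_0=x^{k-3}\langle x^5,y^5\rangle$, and fix a Pl\"ucker vector $\omega_0$ of $\Lambda_0$. Let $\mu=\zeta+\zeta^{-1}$, where $\zeta$ is a primitive fifth root of unity. There are two such values $\mu=(-1\pm\sqrt5)/2$, and their squares are different. For each of them the formulas
\begin{equation}\label{param}
\begin{gathered}
q=(\mu\beta u,\ \alpha u+\beta v,\ \mu\alpha v),\qquad
\phi=\alpha^2x^2-\mu\alpha\beta\,xy+\beta^2y^2,\\
c=x^{k-3}(\alpha^5x^5-\beta^5y^5)/\phi,\qquad\omega=\omega_0
\end{gathered}
\end{equation}
give a point of $\hat\calx$ whenever $(\alpha,\beta)\ne0$ and $(u,v)\ne0$. They define a morphism $\iota_\mu:\PP^1\times\PP^1\to\calx_0$ with
\[
\iota_\mu^*\calo(j,l,m,e)=\calo(\delta,w),\qquad\delta=j+2l+3m,\quad w=j.
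\]
We fix one of the points \eqref{param} and verify the hypotheses of Lemma \ref{monoid} there.

\smallskip
(a) Let $F$ be homogeneous and nonzero at this point. Substituting \eqref{param} into $F$ gives, for each $\mu$, a polynomial $P_\mu$ of bidegree $(\delta,w)$. At least one of these is nonzero, so $\delta\ge0$.

Suppose that $\delta=0$, so that $P_\mu=P_\mu(u,v)$. Over $\CC[\sigma]/(\sigma^2)$ substitute
\[
\alpha=1,\qquad\beta=\sigma/\mu,\qquad u=q_1-\sigma q_2/\mu^2,\qquad v=q_2/\mu.
\]
We obtain $q=(\sigma q_1,q_1,q_2)$, $\phi=x^2-\sigma xy$ and $c=x^k+\sigma x^{k-1}y$, none of which depends on $\mu$. Hence
\[
P_\mu(q_1-\sigma q_2/\mu^2,\ q_2/\mu)=P-\sigma\mu^{-2}q_2\,\frac{\partial P}{\partial q_1},
\qquad P=P_\mu(q_1,q_2/\mu),
\]
does not depend on $\mu$. The constant term shows that $P$ is the same for both values of $\mu$. The coefficient of $\sigma$ then gives $\partial P/\partial q_1=0$, so each $P_\mu$ is independent of $u$. The same computation at $\beta=1$, $\alpha=\sigma/\mu$ shows that each $P_\mu$ is independent of $v$. Therefore $w=0$.

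\smallskip
(b) We claim that $\mathcal L=\calo(1,-2,1,0)$ is nef on $\calx_0$. The members of $\Lambda_0$ are the forms
\[
x^{k-3}\prod_{\zeta^5=1}(\alpha x-\zeta\beta y),
\]
and $\phi$ must be a product of two of these linear factors. So the image of $\calx_0$ in $\PP(S^2)\times\PP(S^k)$ is a finite union of curves parametrized by $(\alpha:\beta)$. Such a curve has bidegree $(i,5-i)$, where $i\le2$ is the number of factors of $\phi$ taken from the product.

Consider an irreducible curve in $\calx_0$. Suppose that it maps to a point of $\PP(S^2)\times\PP(S^k)$, or onto one of the curves with $i\le1$. Then both $\calo(1,0,0,0)$ and $\calo(0,-2,1,0)$ have non-negative degree on it. Otherwise $i=2$, and after multiplying $\beta$ by a fifth root of unity we see that the curve lies in the image of some $\iota_\mu$. Since $\iota_\mu^*\mathcal L=\calo(0,1)$, the claim follows.

Hence for every $\nu\ge0$ the line bundle $\mathcal L^{\nu}\otimes\calo(1,1,1,0)$ is ample on $\calx_0$. It has $\delta=6$ and $w=\nu+1$. A line bundle which is ample on one fibre of a proper morphism is relatively ample over a neighbourhood of the corresponding point \cite[Th\'eor\`eme 4.7.1]{EGA}. We may take this neighbourhood of $\Lambda_0$ to be the complement of a hypersurface in the Grassmannian. Over it, some positive power of our line bundle has a section which is nonzero at the chosen point. The section extends to $\calx$ after twisting by $\calo(0,0,0,e)$ for large $e$. Neither operation changes the ratio $w/\delta=(\nu+1)/6$, so (b) holds.
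\end{proof}

Lemmas \ref{reduce4} and \ref{conics} together prove Theorem \ref{four}.

\section{Jets of curves and surfaces}

For an integer $a$ and $r\le k$, the group $\UU_k=\GG'_{k,1}$ acts by substitution on
\[
\mathcal F_a^r=t^a\CC[[t]]\big/t^{a+r}\CC[[t]].
\]
We have $W_{r,1}=\mathcal F_1^r$, and the pairing $\mathrm{Res}_{t=0}\,f\,dg$ identifies $W_{r,1}^*$ with $\mathcal F_{-r}^r$.

\begin{prop}\label{cusp}
Let $5\le r,r'\le k$. Let $a,b$ be distinct integers, different from $0$ and $-1$, such that
\begin{equation}\label{generic}
(a+b+2)(a+b+3)(a+b+4)(2a+b+4)(a+2b+4)\ne0.
\end{equation}
Then $\calo(\mathcal F_a^r\oplus\mathcal F_b^{r'})^{\UU_k}$ is not finitely generated.
\end{prop}

\begin{proof}
Write $f=t^a\sum f_it^i$ and $g=t^b\sum g_it^i$. The invariants are graded by triples $(m,m',d)$. Here $m$ and $m'$ are the degrees in $f$ and $g$, and $d$ is the weight when $f_i$ and $g_i$ have weight $i$. Put
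\[
\delta=m+m'-d,\qquad w=am+bm'+d.
\]
Let $\Pi$ be the subspace on which $f_i=g_i=0$ for all $i\ge2$. We will apply Lemma \ref{monoid} at a point of $\Pi$ with $f_0f_1g_0g_1\ne0$.

\smallskip
\noindent\emph{Step 1: condition} (a).
Let $F$ be a homogeneous invariant with $F|_\Pi\ne0$. The polynomial $F|_\Pi$ is homogeneous of degree $\delta$ in $f_0,g_0$, so $\delta\ge0$. If $\delta=0$, then $F|_\Pi$ is a nonzero multiple of $f_1^mg_1^{m'}$. In that case consider
\[
f=\frac{t^a}{a}-\frac{t^{a+1}}{a+1},\qquad g=\frac{t^b}{b}-\frac{t^{b+1}}{b+1},\qquad\xi=\frac{t}{1-t}\,\frac{d}{dt}.
\]
We have $\xi f=t^a$ and $\xi g=t^b$. So the derivative of $F$ along $\xi$ at $(f,g)$ is $\partial F/\partial f_0+\partial F/\partial g_0$, which vanishes. On the other hand $\xi-t\,d/dt$ acts as an element of the Lie algebra of $\UU_k$, so this derivative is also $wF(f,g)$. As $F(f,g)\ne0$, we get $w=0$.

\smallskip
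\noindent\emph{Step 2: two systems of coordinates.}
For condition (b) we only use the first five coefficients of $f$ and $g$. When $f_0g_0\ne0$ put $s=(f/f_0)^{1/a}=t+\cdots$ and expand
\[
g/g_0=s^b(1+c_1s+c_2s^2+c_3s^3+c_4s^4+\cdots).
\]
Each $c_j$ is a rational invariant of degree $(0,0,j)$, and $g_0c_j$ is regular where $f_0\ne0$. Interchanging $f$ and $g$ gives invariants $c'_j$. The group $\UU_5$ acts simply transitively on $\{f_0=1\}\subset\mathcal F_a^5$ and on $\{g_0=1\}\subset\mathcal F_b^5$. Hence $\CC[c_1,\dots,c_4]=\CC[c'_1,\dots,c'_4]$, both being the ring of invariants on the product of these two spaces.

Suppose that an element $P$ of this ring has weight $d$, ordinary degree at most $m'$ in the $c_j$, and ordinary degree at most $m$ in the $c'_j$. Then $f_0^mg_0^{m'}P$ is regular off $\{f_0=g_0=0\}$. It is therefore a polynomial invariant of degree $(m,m',d)$.

\smallskip
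\noindent\emph{Step 3: the image of $\Pi$.}
On $\Pi$ write $f/f_0=t^a(1-aAt)$ and $g/g_0=t^b(1-bBt)$. By Lagrange inversion, for $j\ge1$ the coefficient of $s^{\nu+j}$ in $t^\nu$ is
\[
\frac{\nu}{j!}\,A^j\prod_{i=1}^{j-1}(\nu+j+ia).
\]
Taking $\nu=b$ and $\nu=b+1$, we find that on $\Pi$
\begin{equation}\label{tangent}
c_j=\kappa_j\,(A^j+jA^{j-1}\eta),\qquad\eta=\frac{(a+1)A-(b+1)B}{b-a},
\end{equation}
where
\[
\kappa_1=\frac{b(b-a)}{b+1},\qquad\kappa_j=\frac{b(b-a)}{j!}\prod_{i=1}^{j-2}(b+j+ia)\quad(j=2,3,4).
\]
These constants are nonzero by hypothesis. Put $x_j=c_j/\kappa_j$. In these coordinates \eqref{tangent} parametrizes the tangent surface $\mathcal T\subset\CC^4$ of the curve $(A,A^2,A^3,A^4)$. The classical invariants of the binary quartic,
\[
I=x_4-4x_1x_3+3x_2^2,\qquad
J=\det\begin{pmatrix}1&x_1&x_2\\x_1&x_2&x_3\\x_2&x_3&x_4\end{pmatrix},
\]
vanish on $\mathcal T$. They generate its ideal, because $I$ eliminates $x_4$ and $-J$ then becomes the irreducible polynomial $(x_3-3x_1x_2+2x_1^3)^2+4(x_2-x_1^2)^3$.

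The hypotheses are symmetric in $a$ and $b$. So we also obtain coordinates $x'_j$ proportional to the $c'_j$, and generators $I',J'$ of the same ideal. On $\Pi$ the functions $x_2$ and $x'_2$ are nonzero multiples of
\[
A\bigl((a+b+2)A-2(b+1)B\bigr)\quad\text{and}\quad B\bigl((a+b+2)B-2(a+1)A\bigr).
\]
They are therefore independent, and span the polynomials of weight $2$. Comparing weights, we see that $I'$ is a nonzero multiple of $I$, and that
\[
J'=\lambda J+\mu x_2I+\mu'x'_2I'
\]
for constants $\lambda\ne0$, $\mu$ and $\mu'$. Put $J_0=\lambda J+\mu x_2I=J'-\mu'x'_2I'$. Then $I$ and $J_0$ cut out $\mathcal T$ and have weights $4$ and $6$. Their degrees are at most $2$ and $3$ \emph{in both systems of coordinates}.

\smallskip
\noindent\emph{Step 4: condition} (b).
In $\PP(1,2,3,4)=\mathrm{Proj}\,\CC[c_1,\dots,c_4]$ consider the smooth points
\[
o=\{c_2=c_3=c_4=0\},\qquad o'=\{c'_2=c'_3=c'_4=0\}.
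\]
They are distinct, because $c_1^2$ is a linear combination of $c_2$ and $c'_2$. Blow up $o$ with weights $1,2,3$ in the local coordinates $c_2/c_1^2$, $c_3/c_1^3$, $c_4/c_1^4$, and blow up $o'$ in the same way using the $c'_j$. Let $E$ and $E'$ be the exceptional divisors, and let $H$ be the pull-back of $\calo(1)$.

A monomial in the $c_j$ of weight $d$ and degree $m'$ vanishes to order $d-m'$ along $E$. So the sections of
\[
D(m,m',d)=dH-(d-m')E-(d-m)E'
\]
are exactly the polynomials $P$ of Step 2.

We claim that $D=D(1,1,2)=2H-E-E'$ is nef. It is positive on curves in $E\cup E'$. Since $I$ and $J_0$ are sections of $2D$ and $3D$, the only other curve on which $D$ could be negative is the strict transform $C$ of the curve defined by $\mathcal T$.

Parametrize $C$ by $(A:B)\in\PP^1$. The forms \eqref{tangent} have no common zero, so $H$ has degree $1$. The only parameter mapping to $o$ is $A=0$, where $c_2,c_3,c_4$ vanish to orders exactly $1,2,3$. So $E$ has degree $1$, and by symmetry so does $E'$. Thus $D\cdot C=0$, which proves the claim.

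Fix $e>2$ such that $D(e-1,e-1,e)=eH-E-E'$ is ample. Then $\nu D+D(e-1,e-1,e)$ is ample for all $\nu\ge0$. Our chosen point of $\Pi$ has $AB\ne0$, so its image lies outside $E\cup E'$. Some multiple of this ample divisor therefore has a section giving an invariant which is nonzero at the chosen point. For this invariant
\[
\frac{w}{\delta}=\frac{\nu(a+b+2)+(a+b)(e-1)+e}{e-2}.
\]
This is unbounded in absolute value as $\nu\to\infty$, so Lemma \ref{monoid} applies.
\end{proof}

\section{Generalized Demailly-Semple algebras}

We can now prove the theorems stated in \S3. The assertions about $E^n_{k,p}$ for all $n$, and for $n\ge N$, are equivalent by Lemma \ref{pairs} to those about the Grosshans property.

\begin{proof}[Proof of Theorem \ref{main}]
The group $\GG'_{1,p}=\SL(p)$ is reductive. The group $\UU_{2,p}=\Hom(S^1,S^2)$ is the unipotent radical of a parabolic subgroup of $\SL(W_{2,p})$. By the theorem of Hochschild and Mostow \cite{HM}, the unipotent radical of a parabolic subgroup of a reductive group is a Grosshans subgroup. So $\calo(\SL(N))^{\UU_{2,p}}$ is finitely generated, and hence so is its algebra of $\SL(p)$-invariants. This settles $k\le2$ for every $p$.

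For $p=3$ and $k\ge3$ the Grosshans property fails by Theorems \ref{three} and \ref{four}. By Proposition \ref{restrict}(i) and Lemma \ref{pairs} it then fails for every larger $p$. Finally, if $n\ge p+5$ then Proposition \ref{restrict}(i) and \S2 make $E^8_{3,3}$ a quotient of $E^n_{3,p}$, so the latter is not finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $k\ge6$, and suppose that $\GG'_{k,2}$ is a Grosshans subgroup. By Proposition \ref{restrict}(ii) and Lemma \ref{pairs}, the group $\UU_k$ has finitely generated invariants on
\[
W_{6,1}^*\oplus W_{5,1}^*=\mathcal F^6_{-6}\oplus\mathcal F^5_{-5}.
\]
This contradicts Proposition \ref{cusp} with $(a,b)=(-6,-5)$.

If $\UU_k$ is a Grosshans subgroup of $\SL(k)$, then it has finitely generated invariants on $W_{k,1}\oplus W_{k,1}^*=\mathcal F^k_1\oplus\mathcal F^k_{-k}$. For $(a,b)=(1,-k)$ the product \eqref{generic} is
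\[
(3-k)(4-k)(5-k)(6-k)(5-2k),
\]
so Proposition \ref{cusp} excludes every $k\ge7$.
\end{proof}

The same conclusions hold for the bi-invariants considered in \cite{merker,BK1}.

\begin{corollary}
Let $U$ be a maximal unipotent subgroup of $\GL(n)$. In each case where Theorem \ref{main} or Theorem \ref{small} asserts that $E^n_{k,p}$ is not finitely generated, the algebra $(E^n_{k,p})^U$ is not finitely generated either.
\end{corollary}

\begin{proof}
Finitely many generators of $(E^n_{k,p})^U$ would lie in a finite-dimensional $\GL(n)$-submodule. The subalgebra generated by this submodule is $\GL(n)$-stable and contains every highest weight vector, so it would be all of $E^n_{k,p}$.
\end{proof}

The algebras $E^3_{3,1}$ and $E^4_{4,1}$ are finitely generated by \cite{rousseau} and \cite{merker}. So $\UU_3$ and $\UU_4$ are Grosshans subgroups by Lemma \ref{pairs}, and the table in the introduction is established. Our arguments stop short of a classification for all $p$, since we have not been able to answer the following.

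\begin{question}
Is $\GG'_{k,p}$ a Grosshans subgroup of $\SL(N)$ for any of the five pairs $(k,p)=(5,1)$, $(6,1)$, $(3,2)$, $(4,2)$, $(5,2)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BK1} G. B\'erczi and F. Kirwan, \emph{A geometric construction for invariant jet differentials}, arXiv:1012.1797.

\bibitem{BK2} G. B\'erczi and F. Kirwan, \emph{Invariants for non-reductive group actions}, arXiv:1305.4099.

\bibitem{BK3} G. B\'erczi and F. Kirwan, \emph{Graded unipotent groups and Grosshans theory}, Forum Math. Sigma \textbf{5} (2017), e21.

\bibitem{brenner} H. Brenner, \emph{Some remarks on the affineness of $\mathbb A^1$-bundles}, arXiv:1111.1594.

\bibitem{dem} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 285--360.

\bibitem{gg} M. Green and P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980, 41--74.

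\bibitem{grosshans} F. D. Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. 1673, Springer, 1997.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem{HM} G. Hochschild and G. D. Mostow, \emph{Unipotent groups in invariant theory}, Proc. Nat. Acad. Sci. USA \textbf{70} (1973), 646--648.

\bibitem{merker} J. Merker, \emph{Application of computational invariant theory to Kobayashi hyperbolicity and to Green-Griffiths algebraic degeneracy}, J. Symbolic Comput. \textbf{45} (2010), 986--1074.

\bibitem{mukai} S. Mukai, \emph{Counterexample to Hilbert's fourteenth problem for the 3-dimensional additive group}, RIMS preprint 1343, Kyoto, 2001.

\bibitem{PR} G. Pacienza and E. Rousseau, \emph{Generalized Demailly-Semple jet bundles and holomorphic mappings into complex manifolds}, arXiv:0810.4911.

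\bibitem{roberts} P. Roberts, \emph{An infinitely generated symbolic blow-up in a power series ring and a new counterexample to Hilbert's fourteenth problem}, J. Algebra \textbf{132} (1990), 461--473.

\bibitem{rousseau} E. Rousseau, \emph{\'Etude des jets de Demailly-Semple en dimension 3}, Ann. Inst. Fourier \textbf{56} (2006), 397--421.

\bibitem{tevelev} J. Tevelev, \emph{Hilbert's 14th problem for $\GG_a\times\GG_a$}, arXiv:2612.09366.

\bibitem{zariski} O. Zariski, \emph{The theorem of Riemann-Roch for high multiples of an effective divisor on an algebraic surface}, Ann. of Math. \textbf{76} (1962), 560--615.

\end{thebibliography}

\end{document}
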